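# Furstenberg sets beyond the Ren–Wang bound: branching scales and Mann's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that $E\subset\mathbb R^2$ contains, on each line of a $t$-dimensional family, a set of Hausdorff dimension at least $s$ and Assouad dimension at most $\sigma$. We prove the sharp bound
$$\dim_H E\ge s+\min\{t,\ (t+s/\sigma)/2,\ 1\}.$$
The case $\sigma=1$ is the Ren–Wang theorem, and every $\sigma<1$ strictly improves it in the range $s<t<2-s$. We also prove the sharp analogue for lines in every dimension. In particular, we determine the least Hausdorff dimension of an $(s,t)$-Furstenberg set in $\mathbb R^{d+1}$ for all $s,t,d$. The proof uses no earlier Furstenberg, projection or sum-product theorem.

## 1. Introduction

A set $E\subset\mathbb R^{d+1}$ is an *$(s,t)$-Furstenberg set* if there is a family $\mathcal L$ of lines with $\dim_H\mathcal L\ge t$ and $\dim_H(E\cap\ell)\ge s$ for all $\ell\in\mathcal L$.

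### Previous results

Di Benedetto and Zahl [DZ] proved that planar $(\alpha,2\alpha)$-Furstenberg sets have dimension at least $2\alpha+\frac{\alpha(1-\alpha)}{6(155+68\alpha)}$. Ren and Wang [RW], building on Orponen and Shmerkin [OS1], then proved that every planar $(s,t)$-Furstenberg set satisfies
$$\dim_H E\ge s+\min\Big\{t,\frac{t+s}2,1\Big\}.\tag{1}$$
This is optimal as a function of $s$ and $t$, so a better planar bound must use more information about $E$.

Orponen and Shmerkin [OS2] and Cohen, Shmerkin, Wang and Zakharov [CSWZ] asked which conditions on the fibres $E\cap\ell$ remove the middle term of (1). Together, these papers prove $\dim_H E\ge s+\min\{t,1\}$ when the fibres support uniformly perfect (more generally, "spread-out") measures of dimension $s$. Such measures branch at essentially all scales.

For lines in higher dimensions, Héra [He] proved the bound $s+t/2$, and Zahl [Za] found the sharp bound for unions of full lines. The problem for hyperplanes was solved by Csörnyei and Stull [CS] and Nie [Ni]. See [Ni] also for the prime-field analogue, which Gan reduced to the planar case.

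### New results

For $t>0$ write $t=2m+\tau$, where $m\ge0$ is an integer and $0<\tau\le2$. Define the continuous function
$$\Phi(t,p)=m+\min\Big\{\tau,\ \frac{\tau+p}2,\ 1\Big\}.$$
The Assouad dimension $\dim_A F$ is the infimum of those $\sigma$ for which every set $F\cap B(x,R)$ can be covered by $O((R/r)^\sigma)$ balls of radius $r<R$.

**Theorem 1.** *Let $d\ge1$, $0<t\le2d$ and $0<s\le\sigma\le1$. Let $E\subset\mathbb R^{d+1}$, and let $\mathcal L$ be a family of lines with $\dim_H\mathcal L\ge t$. Suppose that for each $\ell\in\mathcal L$ there is $F_\ell\subset E\cap\ell$ with $\dim_HF_\ell\ge s$ and $\dim_AF_\ell\le\sigma$. Then*
$$\dim_HE\ge s+\Phi(t,s/\sigma).$$
*For all $d,t,s,\sigma$, equality is attained by a compact set.*

The case $d=\sigma=1$ is (1). To my knowledge, the following consequences are new.

* **A sharp improvement of (1).** If $\sigma<1$ and $s<t<2-s$, the planar bound is strictly larger than (1). No uniform perfectness is assumed. For $(\alpha,2\alpha)$-Furstenberg sets it reads
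$$\dim_HE\ge\min\Big\{3\alpha,\ 2\alpha+\frac{\alpha}{2\sigma},\ 1+\alpha\Big\}.$$
At $\alpha=1/2$ this is $1+\frac1{4\sigma}$, compared with $1+\frac1{4536}$ in [DZ] and $1+\frac14$ in [RW].

* **The $(s,t)$-Furstenberg problem for lines in all dimensions.** The Assouad hypothesis is vacuous when $\sigma=1$. So the least dimension of an $(s,t)$-Furstenberg set in $\mathbb R^{d+1}$ is exactly $s+\Phi(t,s)$. In $\mathbb R^3$, for $2<t\le4$, it is $\min\{s+t-1,\frac{3s+t}2,s+2\}$. (No separation of directions is assumed, so this is different from the Kakeya problem.)

Theorem 1 follows from a more general result. For a Borel probability measure $\mu$ on a line, put
$$\operatorname{Br}(\mu,x,\rho)=\big\{j\in\mathbb Z_{\ge0}:\ \mu(B(x,\rho2^{-j}))\le\tfrac12\mu(B(x,2^{-j}))\big\}.$$
We say that $\mu$ has *branching density at least $p$* if, for every $\kappa>0$ and $\mu$-almost every $x$,
$$\liminf_{n\to\infty}\frac1n\big|\operatorname{Br}(\mu,x,n^{-\kappa})\cap[0,n)\big|\ge p.$$
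This property is invariant under affine reparametrisation of the line. We write $\dim\mu\ge s$ if the lower local dimension of $\mu$ is at least $s$ almost everywhere.

**Theorem 2.** *Let $0<t\le 2d$, $0\le s\le1$ and $0<p\le1$. Let $E\subset\mathbb R^{d+1}$ be Borel, and let $\dim_H\mathcal L\ge t$. Suppose that each $E\cap\ell$, $\ell\in\mathcal L$, carries a probability measure $\mu_\ell$ with $\dim\mu_\ell\ge s$ and branching density at least $p$. Then $\dim_HE\ge s+\Phi(t,p)$. This is sharp whenever $0<s\le p$.*

Uniformly perfect measures have branching density $1$. So the planar theorem of [CSWZ] for these measures is contained in the endpoint $p=1$, while (1) is the endpoint $p=s$. There is a corresponding projection theorem.

**Theorem 3.** *Let $\pi_x(a,b)=ax+b$ for $a,b\in\mathbb R^d$. If $\Omega\subset\mathbb R^{2d}$ is Borel with $\dim_H\Omega=t>0$, and $\mu$ has branching density at least $p>0$, then $\dim_H\pi_x\Omega\ge\Phi(t,p)$ for $\mu$-almost every $x$.*

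### Method

We bound the mutual information between a random line $\ell$ and a random point $P$ on it. Suppose that the points on a line branch at scale $Q^{-u}$, and the lines through a point branch at scale $Q^{-v}$. For most such pairs $(u,v)$, a commutator argument gives approximate translation invariance at scale $Q^{-u-v}$. The mutual information is therefore at least the size of a *sumset of scales*, which a form of Mann's theorem estimates sharply.

The commutator step is modelled on the high entropy method of Einsiedler and Katok [EK]. The telescoping that precedes it resembles Tao's entropy decrement argument [Ta]. Saturation along subspaces is central in Hochman's work [Ho], and multi-parameter boxes of point–line pairs were used in [CPZ]. Lemma 5 adapts Dyson's proof [Dy] of Mann's theorem [Ma]. Apart from textbook facts, the only result we quote is Green's removal lemma [Gr].

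## 2. Conventions and the entropy estimate

Logarithms are to base 2, balls are closed, and intervals of indices consist of integers. In Sections 2–6, implicit constants depend only on $d$. We identify $(a,b)\in\mathbb R^d\times\mathbb R^d$ with the line $\{(x,ax+b):x\in\mathbb R\}$.

We write $H$ for entropy and $I$ for mutual information. Adding a variable $Z$ to a conditioning $W$ changes a conditional entropy or mutual information by at most $H(Z|W)$. This is $O(1)$ if $W$ determines $Z$ up to $O(1)$ choices.

For discrete variables $A,W$, let $\Pr(A|W)$ denote the conditional probability of the observed value of $A$ given the observed value of $W$. If $\nu=\Pr(\,\cdot\,|T)$ for an event $T$, the chain rule for relative entropy gives
$$\mathbb E_\nu\log\frac{\nu(A|W)}{\Pr(A|W)}\le\log\frac1{\Pr(T)}.\tag{2}$$

**Proposition 4.** *Given $0<t\le2d$, $0<p\le1$ and $\varepsilon>0$, there is $\kappa>0$ such that the following holds for all large $n$.*

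*Let $\lambda$ be a finitely supported probability measure on $[0,1)^{2d}$ with $\lambda(B(z,r))\le n^3r^t$ for all $z$ and all $r\ge2^{-n}$. Sample $\ell=(a,b)$ from $\lambda$, and then $x$ from a probability measure $\mu_\ell$ on $\mathbb R$. Let $P$ be the point $(x,ax+b)$ rounded down to $2^{-n}\mathbb Z^{d+1}$. Let $G$ be an event with $\Pr(G)\ge n^{-2}$, on which $x\in[0,1)$ and*
$$|\operatorname{Br}(\mu_\ell,x,n^{-\kappa})\cap[0,i)|\ge pi-\kappa n\qquad(0\le i\le n).\tag{3}$$
*Then there is an event $T\subset G$ with $\Pr(T)\ge2^{-\varepsilon n}$ such that, conditionally on $T$,*
$$I(P;\ell)\ge(\Phi(t,p)-\varepsilon)n.$$

Sections 3–6 prove this proposition. For a positive integer $L$ we use the notation
$$Q=2^L,\qquad [z]_j=Q^{-j}\lfloor Q^jz\rfloor\quad(j\in\mathbb Z),\qquad K=16d+28,$$
where the floor is taken coordinatewise. We abbreviate $x_u=[x]_u$ and $a_v=[a]_v$. For $x\in[0,1)$ and $a\in[0,1)^d$, these vanish when the index is nonpositive.

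## 3. Mann's theorem with multiplicities

For a function $k$ on integers, write $k[i,j]=\sum_{v=i}^jk(v)$ and
$$(k\oplus X)(w)=\max\{k(w-u):u\in X,\ u\le w\}.$$

**Lemma 5.** *Let $k:[0,R]\to\mathbb Z_{\ge0}$ and $0\in X\subset[0,R]$. Suppose that*
$$k[0,r]+|X\cap[1,r]|\ge\gamma(r+1)\qquad(0\le r\le R).\tag{4}$$
*Then $\sum_{w=0}^R(k\oplus X)(w)\ge\gamma(R+1)$.*

*Proof.* We induct on $|X|$. Let $e\ge0$ be least such that $k(e+u)<k(e)$ for some $u\in X$ with $e+u\le R$. Put $e=R+1$ if there is no such number. By minimality,
$$k[u,r]\ge k[0,r-u]\qquad\text{if }u\in X,\ u\le r\le R,\ r-u<e.\tag{5}$$
We claim that
$$k[0,r]\ge\gamma(r+1)\qquad(0\le r<e).\tag{6}$$
If $X\cap[1,r]$ is empty, this is (4). Otherwise take $u\in X\cap[1,r]$. By (5), $k[0,r]\ge k[0,u-1]+k[0,r-u]$, and (6) follows by induction on $r$.

If $e=R+1$, which includes the case $X=\{0\}$, we are done because $k\oplus X\ge k$. Otherwise put
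$$Y=\{u\in X:e+u\le R,\ k(e+u)<k(e)\},\qquad X'=X\setminus Y,\qquad k'=k+\mathbf 1_{e+Y}.$$
Then $0\in X'$ and $|X'|<|X|$. If $w=e+y+u\le R$ with $y\in Y$ and $u\in X'$, then
$$k'(e+y)\le k(e)\le k(e+u)\le(k\oplus X)(w).$$
Hence $k'\oplus X'\le k\oplus X$, and it suffices to check (4) for $(k',X')$.

Passing to $(k',X')$ decreases the left side of (4) by $|Y\cap(r-e,r]|$. If this set is nonempty, let $y$ be its least element. By (4), (5) and (6), the new left side is at least
$$k[0,y-1]+|X\cap[1,y-1]|+k[y,r]\ge\gamma y+\gamma(r-y+1).\qquad\square$$

We need a version that tolerates errors. Green's removal lemma [Gr, Theorem 1.5], applied in a cyclic group, states the following. If $A_1,A_2,A_3\subset[-2N,2N]$ and $n_1+n_2=n_3$ has $o(N^2)$ solutions with $n_i\in A_i$, then deleting $o(N)$ elements from each set destroys all solutions.

**Lemma 6.** *Fix $p,\theta>0$ and put $\gamma=\min\{\theta+p,\lceil\theta\rceil\}$. Along a sequence $N\to\infty$, let there be given $c\in[0,N]$, $X\subset[0,N)$, $k:[c,N)\to\{0,\dots,d\}$, numbers $\beta_u(w)\ge0$, and integers $J\to\infty$. Assume:*

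*(a) uniformly in $r$, we have $|X\cap[0,r)|\ge pr-o(N)$ for $0\le r\le N$, and $\sum_{c\le v<r}k(v)\ge\theta(r-c)-o(N)$ for $c\le r\le N$;*

*(b) for some $\delta=o(1)$, all but $o(N^2)$ pairs $(u,v)\in X\times[c,N)$ with $3\le u+v\le N$ satisfy*
$$\beta_u(u+v-j)\ge k(v)-\delta\qquad(j=0,1,2).$$

*Then there is a nonempty $U\subset X$ with $|U|\le J$ and*
$$\sum_{w=1}^N\max_{u\in U}\beta_u(w)\ge\gamma(N-c)-o(N).$$

*Proof.* For $1\le i\le d$ let $A_i=\{v:k(v)\ge i\}$. Let $B_i$ be the set of $w\in[1,N]$ for which fewer than $N/\sqrt J$ elements $u\in X$ satisfy $\beta_u(w)\ge i-\delta$.

By (b), for each $i$ and each $j\in\{0,1,2\}$, the equation $u+v-j=w$ has $o(N^2)$ solutions in $X\times A_i\times B_i$. Delete $o(N)$ elements from these sets to destroy all solutions, for all $i,j$. Let $X'$ be what remains of $X$, and let $k'$ be $k$ reset to zero at every deleted $v$. Then (a) still holds for $X'$ and $k'$. Define
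$$g(w)=\max\{k'(v):\ u+v-j=w\text{ for some }u\in X',\ j\in\{0,1,2\}\},$$
with $\max\emptyset=0$.

For all but $o(N)$ values $w\in[1,N]$, either $g(w)=0$ or $w\notin B_{g(w)}$. Let $U$ consist of $J$ independent uniform samples from $X$. For each such $w$, we have $\max_{u\in U}\beta_u(w)\ge g(w)-\delta$ with probability at least $1-(1-J^{-1/2})^J=1-o(1)$. It therefore suffices to prove
$$\sum_{w=1}^Ng(w)\ge\gamma(N-c)-o(N).$$

Fix $0<p'<p$ and $0<\theta'<\theta$ with $\lceil\theta'\rceil=\lceil\theta\rceil$. Let $u_0\in[0,N]$ minimise $|X'\cap[0,r)|-p'r$, and let $v_0\in[c,N]$ minimise $\sum_{c\le v<r}(k'(v)-\theta')$. Both minima are nonpositive, so (a) gives $u_0=o(N)$ and $v_0=c+o(N)$.

Put $R=N-u_0-v_0$. If $R\le0$, then $N-c=o(N)$ and there is nothing to prove. Otherwise, minimality gives
$$|X'\cap[u_0,u_0+r)|\ge p'r,\qquad\sum_{v_0\le v<v_0+r}k'(v)\ge\theta'r\qquad(0\le r\le R).$$
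In particular $u_0\in X'$ and $k'(v_0)\ge\lceil\theta\rceil$. Set
$$\tilde X=\{0\}\cup\{i\in[1,R]:u_0+i-1\in X'\},$$
$$\tilde k(0)=k'(v_0),\qquad\tilde k(i)=k'(v_0+i-1)\quad(1\le i\le R).$$
Then $\tilde k[0,r]+|\tilde X\cap[1,r]|\ge\lceil\theta\rceil+(\theta'+p')r$. So (4) holds with $\gamma'=\min\{\theta'+p',\lceil\theta\rceil\}$. Moreover $(\tilde k\oplus\tilde X)(i)\le g(u_0+v_0+i-2)$. Lemma 5 gives $\sum_{w=1}^Ng(w)\ge\gamma'R-3d$. Finally let $p'\uparrow p$ and $\theta'\uparrow\theta$. $\square$

## 4. A commutator lemma

For probability measures on a Euclidean space, let $\Delta(\mu,\mu')$ be the infimum of $\mathbb E\min\{1,|Z-Z'|\}$ over couplings of $Z\sim\mu$ and $Z'\sim\mu'$. This is a metric. It is convex and is bounded by total variation distance. It does not increase on taking products with a fixed measure. An $M$-Lipschitz map, $M\ge1$, expands it by a factor of at most $M$.

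Let $\operatorname{dep}(A;A')$ be the $\Delta$-distance between the law of $(A,A')$ and the product of its marginals. If $A$ and $A'$ are within $\delta$ of functions of discrete variables $F$ and $F'$ respectively, Pinsker's inequality gives
$$\operatorname{dep}(A;A')\le\sqrt{I(F;F')}+4\delta.\tag{7}$$

**Lemma 7.** *Let $(\xi,\alpha,\zeta)\in[0,1]\times[0,1]^d\times\mathbb R^d$ be a finitely valued random vector, with $\zeta$ confined to a cube of side $Q^K$. Let $1\le k\le d$, and put*
$$\eta=\operatorname{dep}\big(\xi;(\alpha,\zeta)\big)+\operatorname{dep}\big(\alpha;(\xi,\zeta+\xi\alpha)\big),$$
$$\epsilon=\max_{\xi_0}\Pr(|\xi-\xi_0|\le Q^{-1})+\max_V\Pr(\operatorname{dist}(\alpha,V)\le Q^{-1}),$$
*where $V$ ranges over affine subspaces of dimension $k-1$. Then, for $j=0,1,2$,*
$$H\big([\zeta]_{-j}\,\big|\,[\zeta]_{-j-1}\big)\ge kL-O\big(1+L\epsilon+LQ^{4d+6}\eta\big).$$

*Proof.* Take a copy $\xi'$ of $\xi$ and copies $\alpha_1,\dots,\alpha_k$ of $\alpha$, independent of each other and of $(\xi,\alpha,\zeta)$. Let $\Lambda$ be the law of $\Xi=(\xi,\xi',\alpha,\alpha_1,\dots,\alpha_k,\zeta)$. Define maps on $[0,1]^{2+(k+1)d}\times\mathbb R^d$ as follows:

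* $S$ exchanges $\xi$ and $\xi'$;
* $R_i$ exchanges $\alpha$ and $\alpha_i$, and replaces $\zeta$ by $\zeta+\xi(\alpha-\alpha_i)$.

These maps are $O(1)$-Lipschitz. Making $\xi$ independent of all the other variables moves $\Lambda$ by at most $\eta$ and produces an $S$-invariant law. Hence $\Delta(S\Lambda,\Lambda)\le2\eta$. After the bi-Lipschitz change of variable $\zeta\mapsto\zeta+\xi\alpha$, the map $R_i$ merely exchanges $\alpha$ and $\alpha_i$. The same argument therefore gives $\Delta(R_i\Lambda,\Lambda)=O(\eta)$.

It follows that $C_i=R_iSR_iS$ satisfies $\Delta(C_i\Lambda,\Lambda)=O(\eta)$. Direct calculation shows that $C_i$ fixes every coordinate except $\zeta$, which it translates by
$$h_i=(\xi'-\xi)(\alpha-\alpha_i).$$
Put $M=Q^{2d+3}$. For integers $0\le r_i<M$, the map $C_1^{r_1}\cdots C_k^{r_k}$ adds $\sum r_ih_i$ to $\zeta$, so it is $O(M)$-Lipschitz. Inserting one factor at a time, we see that it moves $\Lambda$ by $O(M^2\eta)$.

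Choose the $r_i$ uniformly and independently, and put $\zeta^*=\zeta+\sum r_ih_i$. By convexity, the laws of $\zeta$ and $\zeta^*$ have a coupling in which they are more than $1$ apart with probability $O(M^2\eta)$. Both variables lie in a cube of side $O(Q^K)$. Consequently
$$\big|H([\zeta]_{-i})-H([\zeta^*]_{-i})\big|=O(1+LM^2\eta)\qquad(0\le i\le3).\tag{8}$$

With probability $1-O(\epsilon)$, we have $|\xi-\xi'|>Q^{-1}$, and each $\alpha_i$ is more than $Q^{-1}$ from the affine span of $\alpha,\alpha_1,\dots,\alpha_{i-1}$. Fix such a value of $\Xi$. The vectors $h_i$ have length $O(1)$ and span a $k$-volume of at least $Q^{-2k}$. Their least singular value is thus $\gtrsim Q^{-2d}$. So the parallelepiped $\Pi=\zeta+\sum_i[0,M]h_i$ contains a $k$-dimensional ball of radius $\gtrsim Q^3$.

For $1\le\rho\le Q^3$, it follows that $\Pi$ meets $O(\operatorname{vol}_k(\Pi)\rho^{-k})$ cubes of the $\rho$-grid, each in $k$-volume $O(\rho^k)$. A uniform point of $\Pi$ therefore has entropy $\log(\operatorname{vol}_k(\Pi)\rho^{-k})+O(1)$ on this grid. Given $\Xi$, the variable $\zeta^*$ can be coupled to within $O(1)$ of such a point. Taking $\rho=Q^j$ and $\rho=Q^{j+1}$, and averaging over $\Xi$, we obtain
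$$H([\zeta^*]_{-j}\mid[\zeta^*]_{-j-1})\ge H([\zeta^*]_{-j}\mid[\zeta^*]_{-j-1},\Xi)\ge kL-O(1+L\epsilon).$$
Now apply (8). $\square$

## 5. Two estimates for random incidences

In this section $P=(x,y)\in[0,1)\times\mathbb R^d$ and $\ell=(a,b)\in[0,1)^d\times\mathbb R^d$ are arbitrary finitely valued random variables, and $N$ is an integer, with
$$|y-ax-b|=O(Q^{-N}),\qquad N\ge Q^K.$$
Fix $c\in[0,N]$. For $0\le u\le N$ and $1\le w\le N$, put
$$Z=(a_c,[b]_c),\qquad z^u=ax_u+b,$$
$$\beta_u(w)=\frac1LH\big([z^u]_w\ \big|\ [z^u]_{w-1},\,x_u,\,a_{w-u},\,Z\big).$$

The first estimate lets us use a different $u$ at each scale $w$.

**Lemma 8.** *For every nonempty $U\subset[0,N)$,*
$$L\sum_{w=1}^N\max_{u\in U}\beta_u(w)\le I(P;\ell\mid Z)+O(|U|N).$$

*Proof.* For $u<u'\le N$, write
$$L\beta_u(w)=H\big([z^u]_w\mid[z^u]_{w-1},x_{u'},a_{w-u},Z\big)+\iota_{u,u'}(w),$$
where
$$\iota_{u,u'}(w)=I\big([z^u]_w;x_{u'}\mid[z^u]_{w-1},x_u,a_{w-u},Z\big)\ge0.$$
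We have $z^{u'}-z^u=a_{w-u}(x_{u'}-x_u)+O(Q^{-w})$. So, given $(x_{u'},a_{w-u})$, the variables $[z^u]_i$ and $[z^{u'}]_i$ determine each other up to $O(1)$ choices, for $i=w-1$ and $i=w$. Also, $a_{w-u}$ determines $a_{w-u'}$. Hence
$$L\beta_u(w)\le L\beta_{u'}(w)+\iota_{u,u'}(w)+O(1).\tag{9}$$

Let $f(w)=H(x_{u'}\mid[z^u]_w,x_u,a_{w-u},Z)$. Then $\iota_{u,u'}(w)\le f(w-1)-f(w)$, and
$$H(x_{u'}|x_u,\ell)\le f(w)\le H(x_{u'}|x_u,Z).$$
Therefore
$$\sum_{w=1}^N\iota_{u,u'}(w)\le I(x_{u'};\ell\mid x_u,Z).\tag{10}$$

List $U\cup\{N\}$ as $u_1<u_2<\cdots$. Iterating (9) gives
$$L\max_{u\in U}\beta_u(w)\le L\beta_N(w)+\sum_i\iota_{u_i,u_{i+1}}(w)+O(|U|).$$
Sum over $w$. By (10) and the chain rule, the $\iota$-terms contribute at most $I(x_N;\ell\mid Z)$. Since $a_{w-N}=0$,
$$L\sum_w\beta_N(w)\le H([z^N]_N\mid x_N,Z)=I([z^N]_N;\ell\mid x_N,Z).$$
These two bounds add up to $I((x_N,[z^N]_N);\ell\mid Z)$. Finally, $P$ determines $(x_N,[z^N]_N)$ up to $O(1)$ choices. $\square$

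Now fix a function $k:[0,N)\to\{0,\dots,d\}$. We measure the failure of branching by
$$\epsilon_1(u)=\max_f\Pr\big(|x-f(\ell,x_u)|\le Q^{-u-1}\big),$$
$$\epsilon_2(v)=\max_V\Pr\big(\operatorname{dist}(a,V(P,a_v))\le Q^{-v-1}\big).$$
Here $f$ ranges over real-valued functions, and $V$ over functions whose values are affine subspaces of dimension $k(v)-1$. Set $\epsilon_2(v)=0$ if $k(v)=0$. A *vertical translation* $(y,b)\mapsto(y+\omega,b+\omega)$ changes neither these numbers nor $I(P;\ell)$.

**Lemma 9.** *After a suitable vertical translation, the following holds. For all pairs $(u,v)$ with $u\ge0$, $v\ge c+K$ and $u+v\le N-K$, and for $j=0,1,2$,*
$$\beta_u(u+v-j)\ge k(v)-O\big(L^{-1}+\epsilon_1(u)+\epsilon_2(v)+\epsilon_3(u,v)\big),$$
*where $\epsilon_3\ge0$ and $\sum_{u,v}\epsilon_3(u,v)=O(N^2/Q)$.*

*Proof.* All sums are over the stated pairs. For such a pair put
$$w=u+v,\qquad z=z^u,\qquad z'=y-a_v(x-x_u),\qquad g=a_vx_u\in Q^{-w}\mathbb Z^d.$$
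Then
$$z'-z=(a-a_v)(x-x_u)+O(Q^{-N})=O(Q^{-w}).\tag{11}$$

*Step 1: two nearly equal conditionings.* Define
$$W=(x_u,a_v,[z]_{w-K},[z-g]_{w-K}),$$
and define $W'$ in the same way with $z'$ in place of $z$. Then $W$ is a function of $(\ell,x_u)$, and $W'$ is a function of $(P,a_v)$.

Let $\chi(u,v)=\Pr(W\ne W')$. A vertical translation adds $\omega$ to both $z$ and $z'$. By (11), the average of $\chi(u,v)$ over $\omega\in[0,1)^d$ is $O(Q^{-K})$. Fix a translation for which $\sum\chi=O(N^2Q^{-K})$. Each of $W,W'$ determines the other up to $O(1)$ choices, so Fano's inequality gives
$$H(W|W')+H(W'|W)=O(\sqrt\chi).\tag{12}$$

*Step 2: approximate independence.* For $i\in\mathbb Z$ put
$$F_i=(x_u,a_i,[z^u]_{u+i}),\qquad F_i'=(a_v,x_i,[y-a_vx]_{v+i}).$$
In both sequences, each term determines the preceding ones. The first sequence does not depend on $v$, and the second does not depend on $u$.

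Since $g\in Q^{-w}\mathbb Z^d$, the variable $F_{v+K}$ determines $W$, which in turn determines $F_{v-K}$. Thus
$$I(x_{u+K};F_{v+K}\mid W)\le H(x_{u+K}|F_{v-K})-H(x_{u+K}|F_{v+K}).$$
The function $i\mapsto H(x_{u+K}|F_i)$ is nonincreasing, with values in $[0,KL]$. So for fixed $u$, the sum of the right side over $v$ is at most $2K^2L$.

Likewise, since $z'-g=y-a_vx$, the variable $F'_{u+K}$ determines $W'$, which determines $F'_{u-K}$. So for fixed $v$, the sum over $u$ of $I(a_{v+K};F'_{u+K}\mid W')$ is at most $2dK^2L$. By (12), replacing $W'$ by $W$ in this expression costs $O(\sqrt\chi)$. Hence
$$\mathcal I(u,v):=I(x_{u+K};F_{v+K}\mid W)+I(a_{v+K};F'_{u+K}\mid W)$$
satisfies
$$\sum\mathcal I=O(NL+N^2Q^{-K/2})=O(N^2Q^{-K/2}).$$
Define $\epsilon_3=\chi+Q^{4d+6}(\sqrt{\mathcal I}+Q^{-K})$. Since $K/4=4d+7$, Cauchy–Schwarz gives $\sum\epsilon_3=O(N^2/Q)$.

*Step 3: applying the commutator lemma.* We may assume $k(v)\ge1$. Condition on a value of $W$, and apply Lemma 7 with $k=k(v)$ to
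$$\xi=Q^u(x-x_u),\qquad\alpha=Q^v(a-a_v),\qquad\zeta=Q^wz.$$
By (11), $\zeta+\xi\alpha=Q^wz'+O(Q^{-K})$. Thus, up to errors $O(Q^{-K})$,

* $\xi$ is a function of $x_{u+K}$, and $(\alpha,\zeta)$ is a function of $F_{v+K}$;
* $\alpha$ is a function of $a_{v+K}$, and $(\xi,\zeta+\xi\alpha)$ is a function of $F'_{u+K}$.

By (7) and Jensen's inequality, the average of $\eta$ over $W$ is $O(\sqrt{\mathcal I}+Q^{-K})$.

The average of $\epsilon$ over $W$ is at most $\epsilon_1(u)+\epsilon_2(v)+\chi$. Indeed, the maximising point is a function of $W$, hence of $(\ell,x_u)$. The maximising subspace is a function of $W$, so it agrees with a function of $(P,a_v)$ outside an event of probability $\chi$.

Averaging Lemma 7 now gives
$$\frac1LH([z]_{w-j}\mid[z]_{w-j-1},W)\ge k(v)-O(L^{-1}+\epsilon_1(u)+\epsilon_2(v)+\epsilon_3(u,v)).$$
Since $v\ge c+K$, the variable $W$ determines $a_c$, and it determines $b=z-ax_u$ to within $O(Q^{-c})$. Adding $Z$ to the conditioning therefore costs $O(1)$ entropy. Finally, $W$ determines $(x_u,a_{v-j})$, and replacing $W$ by this pair can only increase the entropy. $\square$

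## 6. Proof of Proposition 4

If the proposition failed, there would be a sequence of counterexamples with $\kappa\to0$ and $n\to\infty$. All $o(\cdot)$ notation refers to this sequence. Put
$$L=\Big\lfloor\frac{\log n}{2K}\Big\rfloor,\qquad N=\lfloor n/L\rfloor,\qquad g=\lceil\kappa\log n\rceil,\qquad h=\lfloor\sqrt{L/g}\rfloor.$$
Then $L,h\to\infty$, $hg=o(L)$, $NL=n-o(n)$, and eventually $N\ge Q^K$.

**Step 1: fixing the branching scales.** Let $D_u=[x_u,x_u+Q^{-u})$, and let $3D_u$ be the union of $D_u$ and its two neighbours. For $u,v\in[0,N)$ define the random variables
$$q_u=\frac{\mu_\ell(3D_{u+1})}{3\mu_\ell(3D_u)},\qquad q_v'=\Pr(a_{v+1}\mid P,a_v).$$
Let $X=\{u:q_u\le2^{-h}\}$. Let $k(v)$ be the least $k\in\{0,\dots,d-1\}$ with $q_v'\ge Q^{-k}/L$, and put $k(v)=d$ if there is none.

The pair $(X,k)$ takes at most $(2d+2)^N$ values. It is therefore constant on an event $T\subset G$ with
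$$\log(1/\Pr(T))=O(N)=o(n).$$
Let $\nu=\Pr(\,\cdot\,|T)$. From now on, entropies and the quantities of Section 5 are computed under $\nu$. The first coordinate of $P$ has the same truncations $x_u$, $u\le N$, as $x$.

Suppose that the block $[uL,(u+1)L)$ contains more than $hg$ elements of $\operatorname{Br}(\mu_\ell,x,n^{-\kappa})$. Using every $g$-th one, we get
$$\mu_\ell(3D_{u+1})\le\mu_\ell(B(x,2Q^{-u-1}))\le2^{-h}\mu_\ell(B(x,Q^{-u}))\le2^{-h}\mu_\ell(3D_u),$$
so $u\in X$. Hence (3) gives $prL-\kappa n\le L|X\cap[0,r)|+hgN$, that is,
$$|X\cap[0,r)|\ge pr-o(N)\qquad(0\le r\le N).\tag{13}$$
Also, given $(P,a_v)$, at most $LQ^{k(v)}$ values of $a_{v+1}$ occur on $T$. Thus
$$H(a_{v+1}\mid P,a_v)\le k(v)L+\log L.\tag{14}$$

**Step 2: branching survives the conditioning.** Put $\nu_u=\nu(x_{u+1}|\ell,x_u)$ and $\nu_v'=\nu(a_{v+1}|P,a_v)$. On $T$ we have
$$\prod_u\nu_u=\nu(x_N|\ell),\qquad\prod_uq_u\ge3^{-N}\Pr(x_N|\ell),$$
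$$\prod_v\nu'_v=\nu(a_N|P),\qquad\prod_vq'_v=\Pr(a_N|P).$$
By (2), both $\sum_u\mathbb E_\nu\log(\nu_u/q_u)$ and $\sum_v\mathbb E_\nu\log(\nu'_v/q'_v)$ are at most $O(N)$.

For fixed $(\ell,x_u)$, the values of $q_u$ sum to at most $1$ as $x_{u+1}$ varies. So $\mathbb E_\nu(q_u/\nu_u)\le1$, and likewise $\mathbb E_\nu(q'_v/\nu'_v)\le1$. Since $\log^+z\le\log z+1/z$, we obtain
$$\sum_u\mathbb E_\nu\log^+(\nu_u/q_u)+\sum_v\mathbb E_\nu\log^+(\nu'_v/q'_v)=O(N).\tag{15}$$

Given $(\ell,x_u)$, the event defining $\epsilon_1(u)$ allows at most three values of $x_{u+1}$. Hence, for $u\in X$,
$$\epsilon_1(u)\le\nu(\nu_u>2^{h/2}q_u)+3\cdot2^{-h/2}.$$
If $k(v)\ge1$, then $q_v'<Q^{1-k(v)}/L$ on $T$. Given $(P,a_v)$, the event defining $\epsilon_2(v)$ allows $O(Q^{k(v)-1})$ values of $a_{v+1}$. Hence
$$\epsilon_2(v)\le\nu(\nu'_v>\sqrt L\,q'_v)+O(L^{-1/2}).$$
By (15) and Markov's inequality,
$$\sum_{u\in X}\epsilon_1(u)+\sum_v\epsilon_2(v)=o(N).\tag{16}$$

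**Step 3: splitting the scales.** Fix $\theta>0$ and put $\gamma=\min\{\theta+p,\lceil\theta\rceil\}$. Choose $c\in[0,N]$ to minimise $\sum_{v<c}(k(v)-\theta)$. Then
$$\sum_{v<c}k(v)\le\theta c,\qquad\sum_{c\le v<r}k(v)\ge\theta(r-c)\quad(c\le r\le N).\tag{17}$$
Apply Section 5 with this $c$, after the translation supplied by Lemma 9.

Hypothesis (a) of Lemma 6 holds by (13) and (17). Hypothesis (b) follows from Lemma 9, (16) and Markov's inequality, since Lemma 9 omits only $O(N)$ of the relevant pairs. Lemma 6 with $J=\lfloor\sqrt L\rfloor$, followed by Lemma 8, gives
$$I(P;\ell\mid Z)\ge\gamma(N-c)L-o(n).$$

Each value of $Z$ has $\nu$-probability $O(n^3Q^{-tc}/\Pr(T))$, so $H(Z)\ge tcL-o(n)$. The pair $(P,a_c)$ determines $Z$ up to $O(1)$ choices. By (14) and (17),
$$H(Z|P)\le H(a_c|P)+O(1)\le\theta cL+o(n).$$
Since $Z$ is a function of $\ell$, we conclude that
$$\begin{aligned}I(P;\ell)&=I(P;Z)+I(P;\ell\mid Z)\\&\ge(t-\theta)cL+\gamma(N-c)L-o(n)\\&\ge\min\{t-\theta,\ \theta+p,\ \lceil\theta\rceil\}\,n-o(n).\end{aligned}$$
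If $\tau>p$, take $\theta=m+(\tau-p)/2$. The minimum is then $\Phi(t,p)$. If $\tau\le p$, take $\theta=m+\varepsilon/2$. The minimum is then at least $\Phi(t,p)-\varepsilon/2$. In both cases the conclusion of the proposition holds far along the sequence, a contradiction. $\square$

## 7. The lower bounds

### Proof of Theorem 2

Fix $0<t'<t$, $0<p'<p$, $s'<s$ and $\varepsilon>0$. (If $s=0$, take $s'=0$.) Let $\kappa$ be given by Proposition 4 for $t',p',\varepsilon$.

By countable stability of Hausdorff dimension, we may pass to a subfamily of dimension greater than $t'$ and change affine coordinates so that $\mathcal L\subset[0,1)^{2d}$. We may also arrange that each $\mu_\ell$, transferred to the $x$-axis, gives positive mass to $[0,1)$.

For an integer $n_1$, let $G_\ell$ be the set of $x\in[0,1)$ such that $(x,ax+b)\in E$ and, for all $i\ge n_1$,
$$\mu_\ell(B(x,2^{-i}))\le2^{-s'i},\qquad|\operatorname{Br}(\mu_\ell,x,i^{-\kappa})\cap[0,i)|\ge p'i.$$
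For each $\ell$, we have $\mu_\ell(G_\ell)\ge1/n_1$ once $n_1$ is large. Passing to a further subfamily, we may assume that one $n_1$ works for all $\ell$, and that the Hausdorff content $\mathcal H^{t'}_\infty(\mathcal L)$ is positive. For $n\ge n_1/\kappa$, every $x\in G_\ell$ satisfies (3) with $p'$ in place of $p$.

Let $\Gamma>\dim_HE$, and let $n_2$ be large. Cover $E$ by dyadic cubes of side at most $2^{-n_2}$, using at most $2^{\Gamma n}$ cubes of side $2^{-n}$. Let $E_n$ be the union of those of side $2^{-n}$. Since $\sum_{n\ge n_2}n^{-2}<\min\{1/n_1,\mathcal H^{t'}_\infty(\mathcal L)\}$, there is $n\ge n_2$ for which
$$\mathcal L_n=\big\{\ell\in\mathcal L:\ \mu_\ell\{x\in G_\ell:(x,ax+b)\in E_n\}\ge n^{-2}\big\}$$
satisfies $\mathcal H^{t'}_\infty(\mathcal L_n)\ge n^{-2}$.

Apply Frostman's lemma to the union of the closed dyadic $2^{-n}$-cubes meeting $\mathcal L_n$, and move the mass of each cube to a point of $\mathcal L_n$ in it. This gives a finitely supported probability measure $\lambda$ on $\mathcal L_n$ with $\lambda(B(z,r))=O(n^2r^{t'})$ for $r\ge2^{-n}$.

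Apply Proposition 4 with $G=\{x\in G_\ell,\ (x,ax+b)\in E_n\}$, and condition on the resulting event $T$. On $G$ we have $\Pr(P|\ell)\le2^{-s'n}$. So (2) gives $H(P|\ell)\ge(s'-\varepsilon)n$. Therefore
$$\Gamma n\ge H(P)=H(P|\ell)+I(P;\ell)\ge\big(s'+\Phi(t',p')-2\varepsilon\big)n.$$
The lower bound follows from the continuity of $\Phi$. $\square$

### Proof of Theorem 1

**Lemma 10.** *Let $\mu$ be a probability measure carried by $F\subset[0,1)$. If $\mu(B(x,r))=O(r^s)$ and $\dim_AF\le\sigma$, then $\mu$ has branching density at least $s/\sigma$.*

*Proof.* Fix $\sigma'>\sigma$. Fix $L$ so large that every $Q$-adic interval has at most $Q^{\sigma'}$ children meeting $F$. With $D_u$ as in Section 6, put $f_u(x)=\log\big(\mu(3D_u)/\mu(3D_{u+1})\big)$. For $S\subset[0,N)$,
$$\int2^{\sum_{u\in S}f_u}\,d\mu\le\sum_{D_N:\,\mu(D_N)>0}\ \prod_{u\in[0,N)\setminus S}\frac{\mu(3D_{u+1})}{\mu(3D_u)}\le3^NQ^{\sigma'|S|}.$$
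The last inequality follows by summing one level at a time.

By Markov's inequality and a union bound, outside a set of measure $(3/4)^N$ we have $\sum_{u\in S}f_u\le\sigma'L|S|+3N$ for all $S$ simultaneously. By Borel–Cantelli, for almost every $x$ this holds for all large $N$. Taking $S=\{u<N:f_u(x)\ge1\}$ gives
$$sLN-O(1)\le\sum_{u<N}f_u(x)\le\sigma'L|S|+4N.$$
If $1\le u\in S$ and $(u-1)L\le j<uL$, then $B(x,Q^{-2}2^{-j})\subset3D_{u+1}$ and $3D_u\subset B(x,2^{-j})$. So $j\in\operatorname{Br}(\mu,x,Q^{-2})$. This set therefore has lower density at least $(s-4/L)/\sigma'$. It is contained in $\operatorname{Br}(\mu,x,n^{-\kappa})$ for large $n$. Let $L\to\infty$ and $\sigma'\downarrow\sigma$. $\square$

To prove the lower bound in Theorem 1, enlarge $E$ to a Borel set of the same dimension. Each $\overline{F_\ell}\cap E$ is Borel, with Hausdorff dimension at least $s$ and Assouad dimension at most $\sigma$. For $0<s'<s$, Frostman's lemma gives a compactly supported probability measure $\mu_\ell$ on it with $\mu_\ell(B(x,r))=O_\ell(r^{s'})$. By Lemma 10 and Theorem 2, $\dim_HE\ge s'+\Phi(t,s'/\sigma)$. Let $s'\uparrow s$. $\square$

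### Proof of Theorem 3

Fix $t',p',\varepsilon,\kappa$ as in the proof of Theorem 2. By affine changes of coordinates and Frostman's lemma, it suffices to treat $x\in[0,1)$ and a compact $\Omega\subset[0,1)^{2d}$ carrying a probability measure $\lambda_0$ with $\lambda_0(B(z,r))=O(r^{t'})$.

Suppose that the Borel set $\{x\in[0,1):\mathcal H^\Gamma_\infty(\pi_x\Omega)=0\}$ has positive $\mu$-measure. Choose a subset $G_0$ of positive measure on which (3), with $p'$, holds for all $n$ beyond a fixed threshold. Let $n_2$ be large. For $x\in G_0$, cover $\pi_x\Omega$ by finitely many open balls with rational centres and radii $2^{-n}$, $n\ge n_2$, using at most $2^{\Gamma n}$ balls of radius $2^{-n}$. Taking the first such cover in a fixed enumeration makes the choice Borel in $x$.

For some $n\ge n_2$, with $\lambda_0\times\mu$-probability at least $n^{-2}$, we have $x\in G_0$ and $\pi_x\ell$ lies in a chosen ball of radius $2^{-n}$. Let $\lambda$ be the law of $\ell$ rounded down to the $2^{-n}$-grid, and put $\mu_\ell=\mu$. Let $G$ be the event that $x\in G_0$ and $\pi_x\ell$ is within $O(2^{-n})$ of such a ball.

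Apply Proposition 4 and condition on $T$. Since $x$ and $\ell$ were independent before conditioning, $I(x;\ell)\le\log(1/\Pr(T))\le\varepsilon n$. Hence
$$(\Phi(t',p')-\varepsilon)n\le I(P;\ell)\le I(x;\ell)+H(P|x)\le(\varepsilon+\Gamma)n+O(1).$$
Letting $n_2\to\infty$, and then $\varepsilon\to0$, $t'\uparrow t$ and $p'\uparrow p$, gives $\Gamma\ge\Phi(t,p)$. $\square$

## 8. Sharpness

The examples are thinned versions of the usual lattice construction (see [Wo]). For $S\subset\mathbb N$, let
$$C(S)=\Big\{\sum_{j\in S}e_j2^{-j}:e_j\in\{0,1\}\Big\}.$$
Its Hausdorff dimension is the lower density of $S$. Its coin-tossing measure satisfies a Frostman bound with every smaller exponent.

Put $n_i=i!$. For $0\le\vartheta\le1$ let $S_\vartheta=\mathbb N\cap\bigcup_i(n_{i-1},\vartheta n_i]$. This set has lower density $\vartheta$, attained along the sequence $(n_i)$. For large $i$, every point of $C(S_\vartheta)$ is within $2^{-n_i}$ of $2^{-\lfloor\vartheta n_i\rfloor}\mathbb Z$.

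Given $0<s\le\sigma\le1$, put $p=s/\sigma$ and
$$F=C\big(S_p\cap\{\lceil j/\sigma\rceil:j\ge1\}\big).$$
Every interval of length $l$ in $\mathbb N$ contains $\sigma l+O(1)$ numbers of the form $\lceil j/\sigma\rceil$. Hence $\dim_AF\le\sigma$ and $\dim_HF=s$. Moreover, $F$ is covered by $2^{(s+o(1))n_i}$ intervals of length $2^{-n_i}$.

Write $t=2m+\tau$, so that $m+1\le d$. Put $\varphi=\min\{\tau,(\tau+p)/2,1\}$ and $\theta=\tau-\varphi\in[0,1]$. Let
$$A=C(S_\theta),\qquad B=C(S_\varphi),\qquad Y=\{ax+b:a\in A,\ x\in F,\ b\in B\}.$$
The set $Y$ is covered by $O(2^{\varphi n_i})$ intervals of length $2^{-n_i}$. This is clear if $\theta=0$ or $\varphi=1$. Otherwise $\varphi=\theta+p$, and for large $i$ each $ax+b$ is within $O(2^{-n_i})$ of $2^{-\lfloor\varphi n_i\rfloor}\mathbb Z$.

Now take the compact set
$$E=F\times Y\times[0,2]^m\times\{0\}^{d-m-1}.$$
Let $\mathcal L$ consist of the lines with slope in $A\times[0,1]^m\times\{0\}^{d-m-1}$ and intercept in $B\times[0,1]^m\times\{0\}^{d-m-1}$. Then $\dim_H\mathcal L\ge\theta+\varphi+2m=t$, and $E$ contains an affine copy of $F$ on each of these lines. The coverings at the scales $2^{-n_i}$ give
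$$\dim_HE\le s+\varphi+m=s+\Phi(t,p).$$
So Theorem 1 is sharp. By Lemma 10, the coin-tossing measure on $F$ has branching density at least $p$. Taking $\sigma=s/p$ therefore shows that Theorem 2 is sharp for all $0<s\le p\le1$. $\square$
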